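\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\ps}{\mathsf s}

\begin{document}

\title{Dynamics of quantum ferromagnets at long wavelengths:\\ derivation of the Landau-Lifshitz equation at fixed spin}
\author{Claude}
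\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, at long wavelengths and low energy, the many-body evolution of a saturated, frustration-free ferromagnet with short range interactions and fixed spin converges to the Landau-Lifshitz equation. The result covers the spin-$1/2$ Heisenberg model and Tasaki's Hubbard model, in every dimension.
\end{abstract}

\section{Introduction and main results}

A rotation invariant ferromagnet has one fully polarized ground state for each direction in space. If this direction varies slowly, over lengths $1/h\gg1$, it is expected to precess on times of order $1/h^2$ according to the classical equation of Landau and Lifshitz \cite{LL}. Herring and Kittel \cite{HK} argued that this description holds for localized spins and for itinerant electrons alike. Deriving it from the Schr\"odinger equation is a hydrodynamic limit problem for a strongly interacting system, because at spin $1/2$ with nearest neighbor coupling the Hamiltonian has no small parameter. In this paper we give such a derivation. We prove convergence with a rate for as long as the classical solution is smooth, and convergence to a mixture of weak solutions for arbitrary times and arbitrary low energy data.

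\medskip

To our knowledge, the earlier rigorous derivations require either a large spin or an interaction of mean-field type. The closest are those of Moser, Prets and Spitzer \cite{MPS} and of Fr\"ohlich, Knowles and Lenzmann \cite{FKL}. The continuum limit for classical spins was studied in \cite{SSB}. At fixed spin and short range, linear spin wave theory is known to give the leading term of the free energy \cite{CGS}, while the nonlinear dynamics has been obtained by formal coherent state arguments; see for example \cite{Kr}. For general quantum systems, the derivation of the Euler equations in \cite{NY} rests on an unproved ergodicity hypothesis. No hypothesis on the dynamics is needed here.

\medskip

Our starting point is the idea used by Hainzl and Schlein \cite{HS} to obtain the Gross-Pitaevskii equation from BCS theory. If the energy is within relative order $h^2$ of its minimum, then its conservation fixes the microscopic structure at all times. One can therefore project the equation of motion onto the one soft mode, bound everything else by means of a spectral gap, and conclude with a stability estimate for the limiting equation. In \cite{HS} the soft mode is the bound pair. Here it is the magnon. A ferromagnet has no gap, but the spin current is a vector operator and can create only one magnon, and we find a gap in the sector that it reaches at zero momentum.

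\medskip

Each site of $\bZ^d$, $d\ge1$, carries a finite dimensional Hilbert space $\mathfrak h$ with a unitary representation of $SU(2)$, generated by $S=(S^1,S^2,S^3)$. We allow spin systems and fermions. For fermions, $\mathfrak h$ is the Fock space of finitely many spin-$1/2$ orbitals, and observables are even. In both cases observables with disjoint supports commute.

We write $A_x=\tau_xA$ for the translates of an observable $A$, and $[A]_r$ for its trace preserving conditional expectation onto $Q_r=[-r,r]^d$. Let $\cA$ be the algebra of observables with $\|A-[A]_r\|=O(r^{-k})$ for all $k$. Each $A\in\cA$ has an \emph{expansion} $A=\sum_{r\geq1}A^{(r)}$, by which we always mean that $A^{(r)}$ is supported in $Q_r$ and that $\|A^{(r)}\|$ decays faster than any power. We call $A$ \emph{exponentially localized} if $\|A-[A]_r\|\le Ce^{-cr}$, and of \emph{finite spin} if its rotations span a finite dimensional space. A \emph{vector operator} is a triple in $\cA$ that rotates like $S$. Statements about triples are meant componentwise.

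Fix the projection $p$ onto an irreducible subspace of $\mathfrak h$ of spin $s\ge1/2$, and put $\sigma=pS/s$. For $n\in\bS^2$, let $|n\rangle\in p\mathfrak h$ be a unit vector with $n\cdot\sigma|n\rangle=|n\rangle$, and let $\omega_n$ be the corresponding product state. The function $n\mapsto\omega_n(A)$ is the \emph{symbol} of $A$. It is a polynomial if $A$ has finite spin. For finite $X\subset\bZ^d$, let $P_X$ project onto the span of the vectors $|n\rangle^{\otimes X}$. This span is irreducible, so operators on it are determined by their coherent state expectations. Thus an observable supported in $X$ has zero symbol exactly when $P_XAP_X=0$. We set $q_j=1-P_{\{0,e_j\}}$, and note that $q_j\geq 1-p$.

\bigskip

\noindent{\bf Condition 1.} The Hamiltonian is $H=\sum_x\Phi_x$ with $\Phi=B^2$, where $B=B^*$ is exponentially localized and rotation invariant. It is invariant under time reversal: there is an antilinear $*$-automorphism $\Theta$, acting in the same way on each site, with $\Theta S=-S$, $\Theta p=p$ and $\Theta B=B$. Finally, $\omega_n(\Phi)=0$ for all $n$, and
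\begin{equation}\label{eq:stab}
q_j\le\sum_xc_x\Phi_x\quad(j=1,\dots,d),\qquad\text{with } c_x\ge0,\quad\sum_x(1+|x|^2)\,c_x<\infty .
\end{equation}

\bigskip

\noindent For $\Phi\geq0$ of finite range, (\ref{eq:stab}) holds as soon as the zero energy vectors in some cube are annihilated by the $q_j$. The basic example is the Heisenberg model, where $p=1$ and $\Phi=\sum_j(s^2-S_0\cdot S_{e_j})\ge2s\sum_jq_j$. In Appendix \ref{sec:hub} we verify Condition 1 for Tasaki's Hubbard model \cite{Ta}, in which electrons hop in dispersive bands and repel each other on each site.

The only trace of $H$ in the limit is the stiffness matrix $D$, which gives the least energy needed to twist the magnetization. With $\uparrow\,=(0,0,1)$, it is defined by
\begin{equation}\label{eq:D}
\xi\cdot D\xi=2\inf_{K=K^*\in\cA}\ \omega_\uparrow\Big(\Big(\sum_xi\big[(\xi\cdot x)S^1_x+K_x,B\big]\Big)^2\Big),\qquad\xi\in\bR^d .
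\end{equation}
Lemma \ref{lm:corr} shows that this is a positive definite quadratic form, and that $K=0$ is optimal if $p=1$. For the Heisenberg model, $D=s^2\,\mathrm{Id}$.

\medskip

Let $L\ge2$ be an integer, $h=1/L$, $\Lambda=\{1,\dots,L\}^d$ and $\bT^d=\bR^d/\bZ^d$. A \emph{family} is a finite sum $A(y)=\sum_i\phi_i(y)A^i$, with $\phi_i\in C^\infty(\bT^d)$ and $A^i\in\cA$. We fix a self-adjoint family $V$ built from exponentially localized observables of finite spin. It describes magnetic fields and anisotropies, and may be zero. We write $v(y,n)=\omega_n(V(y))$ and extend $v$ to $n\in\bR^3$ as a polynomial. The full Hamiltonian is
\[ H_h=\sum_x\tau_x\big(\Phi+h^2V(hx)\big). \]
We consider states $\ex{\cdot}_0$ of the infinite lattice that are invariant under translations by $L\bZ^d$, and call them periodic. In macroscopic time they evolve by $\ex{A}_t=\ex{e^{itH_h/h^2}Ae^{-itH_h/h^2}}_0$; see Appendix \ref{sec:LR}. For a family $A$ we put
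\[ \av A=\av A_t=h^d\sum_{x\in\Lambda}\ex{\tau_xA(hx)}_t,\qquad\qquad \cE_h=h^{-2}\av\Phi+\av V . \]
Repeated indices $j,k$ are summed, and $\Delta_D=D_{jk}\partial_j\partial_k$. The classical energy of $m:\bT^d\to\bS^2$ is
\[ \cE(m)=\cE_0(m)+\int v(y,m)\,dy,\qquad\cE_0(m)=\frac12\int D_{jk}\,\partial_jm\cdot\partial_km\,dy, \]
and the Landau-Lifshitz equation reads
\begin{equation}\label{eq:LL}
s\,\partial_tm=\partial_j(D_{jk}\,m\times\partial_km)-m\times\nabla_nv(y,m)=m\times\cH,\qquad \cH=\Delta_Dm-\nabla_nv(y,m).
\end{equation}
We measure the distance between the quantum state and $m_t$ by the density of misaligned spins,
\[ \cN(t)=\av{1-m_t\cdot\sigma}_t\ge0 . \]
The rate of convergence will be $\eps_h=h^{2/3}$ for $d=1$, $\eps_h=h|\log h|^{1/2}$ for $d=2$, and $\eps_h=h$ for $d\ge3$.

\begin{theorem}\label{thm:main}
Assume Condition 1, and let $m\in C^\infty([0,t_*]\times\bT^d;\bS^2)$ solve (\ref{eq:LL}). For every periodic initial state with $\cE_h\le E$ and all $t\in[0,t_*]$,
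\begin{equation}\label{eq:main}
\cN(t)\le C\Big(\cN(0)^{1/2}+\big(\cE_h-\cE(m_0)\big)_++\eps_h\Big).
\end{equation}
The constant depends only on the model, on $m$, on $t_*$ and on $E$. For every $A\in\cA$,
\begin{equation}\label{eq:local}
h^d\sum_{x\in\Lambda}\big|\ex{A_x}_t-\omega_{m_t(hx)}(A)\big|^2\le C_A\big(\cN(t)+h^2\big).
\end{equation}
For every smooth $m_0$ there are initial states with $\cN(0)\le Ch^2$ and $\cE_h=\cE(m_0)+O(h)$, so that $\cN(t)\le C\eps_h$. If $p=1$, the product state $\bigotimes_x|m_0(hx)\rangle$ is one of them.
\end{theorem}

The second result needs neither a smooth solution nor well prepared data. For $f\in C_c^\infty(\bR^d;\bR^3)$, let $\sigma(f)=h^d\sum_xf(hx)\cdot\sigma_x$.

\begin{theorem}\label{thm:weak}
Assume Condition 1, fix $t_*>0$, and take any sequence of periodic initial states with $h\to0$ and $\cE_h\le E$. There are a subsequence and a random field $m$ on $[0,t_*]\times\bR^d$ such that
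\[ \ex{\sigma(f_1)\cdots\sigma(f_\ell)}_t\longrightarrow\mathbb E\prod_{i=1}^\ell\int f_i\cdot m_t\,dy \]
for all $t\in[0,t_*]$ and all $f_1,\dots,f_\ell$. Almost surely, $m$ is weak-$*$ continuous in $t$, $|m|=1$ almost everywhere, $\nabla m\in L^2_{\rm loc}([0,t_*]\times\bR^d)$, and $m$ solves the divergence form of (\ref{eq:LL}) in the sense of distributions.
\end{theorem}

{\bf Remarks:}
\begin{itemize}
\item For the spin-$1/2$ Heisenberg model on $\bZ^3$ with product initial data, the magnetization stays within $Ch^{1/2}$, in $L^2$, of the solution of $\partial_tm=\frac12m\times\Delta m$. The XXZ model with anisotropy of order $h^2$ is included through $V$.
\item For $V=0$, smooth data give smooth solutions for short times \cite{DW}. Blow-up is known to occur on $\bR^2$ \cite{MRR}, which is one reason for including Theorem \ref{thm:weak}.
\item Both theorems concern energies of order $h^2$ per site. They do not cover a fixed positive temperature. We do not claim that $\eps_h$ is optimal.
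\item Several tools are borrowed. Correcting a current by a time derivative is the idea of Varadhan's nongradient method \cite{Va}, and we construct the corrector with the spectral filter of Hastings and Wen \cite{HW}. The Gronwall argument belongs to the relative entropy and modulated energy methods \cite{Y,Se}; its classical counterpart is weak-strong uniqueness for (\ref{eq:LL}), as in \cite{DS}. Lemma \ref{lm:repl} is a quantum analogue of the replacement by flows in \cite{JM}, with the flow of \cite{LP}.
\end{itemize}

Both proofs begin with the following a priori bounds, which play the role of the energy bound in \cite{HS}. Let $\cI=\{A\in\cA:\omega_n(A^*A)=0\text{ for all }n\}$. This is a left ideal containing $B$ and the $q_j$.

\begin{proposition}\label{prop}
Assume Condition 1, and consider a periodic initial state with $\cE_h\le E$. Then $\cE_h$ is conserved, and the following bounds hold uniformly in $h$ and $t\in\bR$.
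\begin{itemize}
\item[(i)] $\av\Phi\le Ch^2$, and $\av{1-P_X}^{1/2}\le C|X|(1+\operatorname{diam}X)\,h$ for all finite $X$.
\item[(ii)] Every $A\in\cI$ has an expansion with $A^{(r)}P_{Q_r}=0$, whose terms are vector operators if $A$ is one. Moreover $\av{A^*A}\le C_Ah^2$.
\item[(iii)] If $A\in\cA$ has finite spin and zero symbol, then $|\av{\phi A}|\le C_Ah\|\phi\|_\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
For two families $A$ and $A'$, periodicity gives
\begin{equation}\label{eq:swap}
\sum_{x\in\Lambda}\sum_{z\in\bZ^d}\ex{[\tau_xA(hx),\tau_zA'(hz)]}=\sum_{z\in\Lambda}\sum_{x\in\bZ^d}\ex{[\tau_xA(hx),\tau_zA'(hz)]}.
\end{equation}
For $A=A'$ both sides therefore vanish. Hence $\cE_h$ is conserved, and $\av\Phi\le Ch^2$. By (\ref{eq:stab}), also $\av{q_j}\le Ch^2$. This proves (i) when $|X|=1$.

For $|X|\ge2$, join each $x\in X$ to a fixed $x_0\in X$ by a shortest path $\gamma_x$. We claim that every vector $\psi$ satisfies
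\begin{equation}\label{eq:path}
\|(1-P_X)\psi\|\le C\sum_{x\in X}\ \sum_{\text{bonds }e\subset\gamma_x}\|(1-P_e)\psi\| .
\end{equation}
All these projections commute with each $p_z$, and $1-p_z\le1-P_e$ for $z\in e$. So we may assume that $p_z\psi=\psi$ on the paths. Realize each spin $s$ as the symmetric subspace of $2s$ spins $1/2$. Then $P_X$ is the average over all permutations of the $2s|X|$ spins in $X$. Each permutation is a product of exchanges with one fixed spin at $x_0$, in which every other spin occurs at most twice. Each exchange is a product of transpositions along a path $\gamma_x$, in which every bond occurs at most twice. A transposition $\pi$ across $e$ obeys $\|(1-\pi)\psi\|\le2\|(1-P_e)\psi\|$, and one within a site fixes $\psi$. Since $\|(1-\pi\pi')\psi\|\le\|(1-\pi)\psi\|+\|(1-\pi')\psi\|$, we obtain (\ref{eq:path}). Averaging over translations gives (i).

Let $A\in\cI$. By Schur's lemma, $P_{Q_r}$ is $2s|Q_r|+1$ times the average of the projections onto $|n\rangle^{\otimes Q_r}$. Hence
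\[ \|[A]_rP_{Q_r}\|^2\le(2s|Q_r|+1)\,\|A-[A]_r\|^2 . \]
Thus $[A]_r(1-P_{Q_r})$ converges to $A$ faster than any power. Its increments form the required expansion, because $P_{Q_r}$ decreases with $r$. The bound in (ii) follows from (i) and the triangle inequality.

For (iii), expand $A$ into the increments of $[A]_r$. The symbols $a^{(r)}$ of the terms are polynomials of bounded degree, and they sum to zero. Fix a linear map that assigns to each such polynomial $a$ on $\bS^2$ an observable $\hat a$ with symbol $a$, taken in the span of the monomials
\begin{equation}\label{eq:mono}
\sigma^{\alpha_1}_{e_1}\sigma^{\alpha_2}_{2e_1}\cdots\sigma^{\alpha_\ell}_{\ell e_1},\qquad \ell\geq0 .
\end{equation}
Then $A=\sum_r(A^{(r)}-\hat a^{(r)})$, and every term has zero symbol. If $P_XA'P_X=0$, then $|\ex{A'}|\le2\|A'\|\ex{1-P_X}^{1/2}$. We conclude by (i).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

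Define the vector operators
\[ \nabla_k\sigma=\sigma_{e_k}-\sigma_0,\qquad T_k=q_k\nabla_k\sigma\quad\text{(no sum)},\qquad J_k=i(T_k^*-T_k), \]
the family $W=\sigma-m$, and the covariance matrix
\[ G^{\alpha\beta}(n)=2\big(\omega_n(S^\alpha\sigma^\beta)-sn_\alpha n_\beta\big)=\delta_{\alpha\beta}-n_\alpha n_\beta+i\sum_\gamma\epsilon_{\alpha\beta\gamma}n_\gamma . \]
We use two results from Section \ref{sec:err}. First, by Lemma \ref{lm:corr}, there are self-adjoint vector operators $K_j$ such that the self-adjoint vector operators
\begin{equation}\label{eq:b}
b_j=\sum_xi\big[x_jS_x+\tau_xK_j,B\big]
\end{equation}
satisfy
\begin{gather}
\omega_n(b_j^\alpha b_k^\beta)=\tfrac12D_{jk}G^{\alpha\beta}(n),\label{eq:bb}\\
\big|\av{\phi\,\big(2Bb_j-D_{jk}(J_k-i\nabla_k\sigma)\big)}\big|\le Ch^2\|\phi\|_{C^1}.\label{eq:Bb}
\end{gather}
Second, by Lemma \ref{lm:repl}, a family $A$ of finite spin with symbol $a(y,n)$ satisfies
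\begin{equation}\label{eq:repl}
\av A\approx\int a(y,m)\,dy+\av{\nabla_na(\cdot,m)\cdot W}.
\end{equation}
Here and below, $\approx$ means equality up to $O(\cN+\eps_h)$. Since $-m\cdot W\ge0$ and $\av{-m\cdot W}=\cN$, it does not matter how $a$ is extended off the sphere.

\medskip

\emph{The equation for the magnetization.} For a smooth real vector field $f(t,y)$, let $Y=f\cdot S+h\,\partial_jf\cdot K_j$. Since $B$ commutes with the total spin, Taylor's formula gives, in operator norm,
\[ \sum_zi[\tau_zY(y+hz),B]=h\,\partial_jf(y)\cdot b_j+O(h^2). \]
Therefore
\begin{equation}\label{eq:comm}
h^{-2}\sum_zi\big[\Phi+h^2V(y),\tau_zY(y+hz)\big]=-h^{-1}\partial_jf\cdot(Bb_j+b_jB)+f\cdot M+\Xi B+B\Xi+O(h),
\end{equation}
where $\|\Xi\|\le C$ and $M(y)=\sum_zi[V(y),S_z]$. The family $M$ has finite spin and symbol $-n\times\nabla_nv$. The terms with $\Xi$ have average $O(h)$ by Proposition \ref{prop}(i). Moreover $S-s\sigma=(1-p)S$ has average $O(h^2)$. From (\ref{eq:swap}) and the real part of (\ref{eq:Bb}) we obtain
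\begin{equation}\label{eq:bal}
\frac d{dt}\av Y=s\av{\partial_tf\cdot\sigma}-h^{-1}D_{jk}\av{\partial_jf\cdot J_k}+\av{f\cdot M}+O(h).
\end{equation}

The classical counterpart of $h^{-1}J_k$ is $m\times\partial_km$. We subtract this value and its linearization. For smooth real vector fields $g_1,\dots,g_d$, set
\[ \cR(g)=D_{jk}\av{g_j\cdot(h^{-1}J_k-\sigma\times\partial_km)+\partial_k(g_j\times m)\cdot W}. \]
With $g=\nabla f$, this definition becomes
\begin{align*}
-h^{-1}D_{jk}\av{\partial_jf\cdot J_k}={}&-\cR(\nabla f)+\int f\cdot(m\times\Delta_Dm)\\
&+\av{\big(\Delta_Dm\times f+\Delta_D(f\times m)\big)\cdot W}+O(h).
\end{align*}
We insert this in (\ref{eq:bal}), apply (\ref{eq:repl}) to $f\cdot M$, and use (\ref{eq:LL}). With $\cQ=\Delta_D-\nabla_n^2v(y,m)$, the result is
\begin{equation}\label{eq:lin}
\frac d{dt}\Big(\av Y-s\int f\cdot m\Big)\approx\av{\big(s\,\partial_tf+\cH\times f+\cQ(f\times m)\big)\cdot W}-\cR(\nabla f).
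\end{equation}
The quantity being differentiated equals $s\av{f\cdot W}+O(h)$. The coefficient of $W$ on the right vanishes for $f=m$, by (\ref{eq:LL}). It also vanishes for $f=\cH$, because $\partial_t\cH=\cQ\,\partial_tm$. Introduce the relative energy
\[ \cG(t)=\cE_h-\cE(m_t)+\av{\cH\cdot W}. \]
Both energies are conserved, so these two choices of $f$ yield
\begin{equation}\label{eq:pre}
|\cN(t)-\cN(0)|+|\cG(t)-\cG(0)|\le C\eps_h+C\int_0^t\big(\cN+|\cR(\nabla m)|+|\cR(\nabla\cH)|\big)\,dt' .
\end{equation}

\medskip

\emph{The relative energy controls the current.} We claim that, for every smooth $g$,
\begin{equation}\label{eq:coer}
|\cR(g)|\le\cG+C_g(\cN+\eps_h).
\end{equation}
Put $\eta_j=\partial_jm-g_j\times m$, which is orthogonal to $m$, and $Z=(g_j+i\eta_j)\cdot b_j$. Then
\begin{equation}\label{eq:square}
0\le\av{(h^{-1}B-Z)^*(h^{-1}B-Z)}=h^{-2}\av\Phi-2h^{-1}\operatorname{Re}\av{BZ}+\av{Z^*Z}.
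\end{equation}
We compute the three terms. By (\ref{eq:repl}),
\[ h^{-2}\av\Phi=\cE_h-\av V\approx\cE_h-\int v(y,m)-\av{\nabla_nv\cdot W}. \]
By (\ref{eq:Bb}) and a summation by parts,
\begin{align*}
2h^{-1}\operatorname{Re}\av{BZ}&\approx D_{jk}\av{h^{-1}g_j\cdot J_k-\partial_k\eta_j\cdot\sigma}\\
&\approx\cR(g)+2\cE_0(m)-\av{\Delta_Dm\cdot W}+D_{jk}\av{g_j\cdot(W\times\partial_km)}.
\end{align*}
By (\ref{eq:bb}), and since $D$ is real and symmetric, the symbol of $Z^*Z$ is
\[ \tfrac12D_{jk}\,u_j(n)\cdot u_k(n),\qquad u_j(n)=g_j\times n+\eta_j-(\eta_j\cdot n)n . \]
We have $u_j(m)=\partial_jm$, and the derivative of $u_j$ at $m$ in the direction $w$ is $g_j\times w-(\eta_j\cdot w)m$. Since $m\cdot\partial_km=0$, (\ref{eq:repl}) gives
\[ \av{Z^*Z}\approx\cE_0(m)+D_{jk}\av{g_j\cdot(W\times\partial_km)}. \]
The right side of (\ref{eq:square}) is thus $\approx\cG-\cR(g)$. Applying this to $g$ and to $-g$ proves (\ref{eq:coer}).

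By (\ref{eq:pre}), (\ref{eq:coer}) and Gronwall's lemma,
\[ \cN(t)+\cG(t)_+\le C\big(\cN(0)+\cG(0)_++\eps_h\big). \]
Since $|\ex{\sigma_x}-m(hx)|^2\le2\ex{1-m(hx)\cdot\sigma_x}$, we have $|\av{\cH\cdot W}|\le C\cN^{1/2}$. This proves (\ref{eq:main}).

\medskip

\emph{Local observables.} Let $\Pi_x$ be the projection onto $|m(hx)\rangle$ at the site $x$. The operators $1-\Pi_x$ and $1-m(hx)\cdot\sigma_x$ are comparable, with constants depending only on $s$. For $A$ supported in $Q_r$, inserting $\prod_{z\in Q_r}\Pi_{x+z}$ on both sides of $A_x$ gives
\[ |\ex{A_x}-\omega_{m(hx)}(A)|\le C\|A\|\Big(\sum_{z\in Q_r}\ex{1-\Pi_{x+z}}\Big)^{1/2}+C\|A\|\,r^{d+1}h . \]
Summing over an expansion yields (\ref{eq:local}).

\medskip

\emph{Initial states.} Let $\omega$ be the state $\bigotimes_x|m_0(hx)\rangle$, and let $g_j=m_0\times\partial_jm_0$. Let $\mathcal U$ be the time-one map generated by $ih\sum_z[g_j(hz)\cdot\tau_zK_j,\,\cdot\,]$, and put $\ex A_0=\omega(\mathcal UA)$. This state is periodic. If $p=1$, then $K_j=0$ and it equals $\omega$. Since $\mathcal UA_x=A_x+O(h)$ for $A\in\cA$, we have $\ex{1-\Pi_x}_0^{1/2}\le Ch$ and $\av V_0=\int v(y,m_0)+O(h)$.

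Fix $x$ and let $n=m_0(hx)$. Up to a phase, $|m_0(hx+hz)\rangle=e^{-i\vartheta_z\cdot S}|n\rangle$, where $\vartheta_z=hz_jg_j(hx)+O(h^2|z|^2)$. We expand $\mathcal U$ and these rotations to first order. This gives $\ex{\Phi_x}_0=\omega_n(\tilde B^2)$ with $\tilde B=B+h\,g_j(hx)\cdot b_j+O(h^2)$ in norm. Since $B\in\cI$, (\ref{eq:bb}) implies
\[ \ex{\Phi_x}_0=\tfrac12h^2D_{jk}\,g_j\cdot g_k+O(h^3)=\tfrac12h^2D_{jk}\,\partial_jm_0\cdot\partial_km_0+O(h^3). \]
Hence $\cE_h=\cE(m_0)+O(h)$, and the theorem is proved. \qed

\section{Proof of Theorem \ref{thm:weak}}

In this section the coefficients of a family have compact support in $\bR^d$, and we write $\Sigma(A)=h^d\sum_{x\in\bZ^d}\tau_xA(hx)$. Let $Y_f=s^{-1}\Sigma(f\cdot S+h\,\partial_jf\cdot K_j)$, and let $F,F'$ denote finite products of operators $Y_f$ and $\sigma(f)$. They are bounded uniformly in $h$, and $\|[F,F']\|+\|[B_x,F]\|\le Ch^d$.

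If the vector $\Psi$ represents $\ex\cdot_t$, then $\|B_xF\Psi\|\le C\|B_x\Psi\|+Ch$. The mean of $\|B_xF\Psi\|^2$ over any cube of side $L$ is therefore $O(h^2)$. For compactly supported test functions, this is the only property of the state used in the proofs of Proposition \ref{prop}(i)--(iii) and of (\ref{eq:Bb}). By polarization, those bounds hold for $\ex{F\,\Sigma(\cdot)F'}_t$. The remainders in (\ref{eq:comm}) decay rapidly away from the support of $f$, so we obtain
\begin{equation}\label{eq:bal2}
s\,\ex{F\,ih^{-2}[H_h,Y_f]F'}_t=\ex{F\,\Sigma(-h^{-1}D_{jk}\,\partial_jf\cdot J_k+f\cdot M)F'}_t+O(h).
\end{equation}
The right side is bounded, because $J_k$ has zero symbol. Hence the moments of the $Y_f$ are uniformly Lipschitz in $t$. They differ from the moments of the $\sigma(f)$ by $O(h)$.

Since $\|\sigma(f)\|\le\|f\|_1+o(1)$, a diagonal argument gives a subsequence along which all moments converge for all $t$. The limit is a positive functional on a commutative algebra, whose generators are represented by operators of norm at most $\|f\|_1$. By the spectral theorem, it is given by a probability measure $\mu_t$ on the unit ball of $L^\infty(\bR^d;\bR^3)$, with the weak-$*$ topology. This measure depends continuously on $t$. By uniform approximation, the convergence extends to multilinear sums of the $\sigma_x$ with continuous, compactly supported kernels.

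Let $\zeta\ge0$ be smooth with integral one, supported in the unit ball away from the origin. Put $\zeta_\delta=\delta^{-d}\zeta(\cdot/\delta)$ and
\[ \sigma^\delta=h^d\sum_z\zeta_\delta(hz)\sigma_z,\qquad m^\delta(y)=\int\zeta_\delta(z)m(y+z)\,dz . \]
Below we first let $h\to0$ and then $\delta\to0$.

For $z\ne0$, the operator $1-\sigma_0\cdot\sigma_z$ vanishes on the range of $P_{\{0,z\}}$. By Proposition \ref{prop}(i), its average is at most $Ch^2|z|^2$. For any unit cube $Q$ and any $z\in\bR^d$, it follows that
\[ \int d\mu_t\int_Q\big(1-m^\delta(y)\cdot m^\delta(y+z)\big)\,dy\le C(|z|+\delta)^2 . \]
Let $\delta\to0$. The case $z=0$ gives $|m|=1$. Difference quotients then give $\int d\mu_t\int_Q|\nabla m|^2\le C$.

We now identify the limit of (\ref{eq:bal2}). By Proposition \ref{prop}(iii), $M$ may be replaced by a combination of the monomials (\ref{eq:mono}). Move the factors of a monomial to other distinct sites within distance $\delta/h$. The change has zero symbol and is supported on at most $2\ell$ sites, so it contributes $O(\delta)$ by Proposition \ref{prop}(i). Coinciding sites have vanishing weight as $h\to0$. We may therefore replace each factor by $\sigma^\delta$. In the limit, $\Sigma(f\cdot M)$ becomes $-\int f\cdot(m\times\nabla_nv)$.

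For the current, let $X=\{0,e_k,z\}$ consist of three distinct sites, and put $\Xi=J_k-\sigma_z\times\nabla_k\sigma$. We have $J_k|n\rangle^{\otimes X}=-i\nabla_k\sigma|n\rangle^{\otimes X}$. Using $\sigma^3|{\uparrow}\rangle=|{\uparrow}\rangle$ and $\sigma^2|{\uparrow}\rangle=i\sigma^1|{\uparrow}\rangle$, we find that the three components of $\Xi$ annihilate $|{\uparrow}\rangle^{\otimes X}$. By rotation, $\Xi P_X=0$. Also $\Xi=\Xi^*$ and $(1-q_k)\Xi(1-q_k)=0$. Hence, for each $k$,
\[ \Xi=q_k\Xi(1-P_X)+(1-P_X)(1-q_k)\Xi q_k . \]
For $|z|\le\delta/h$, this operator contributes $O(h\delta)$. So $h^{-1}\Sigma(g\cdot J_k)$ may be replaced by $h^{-1}\Sigma((g\times\sigma^\delta)\cdot\nabla_k\sigma)$, with error $O(\delta)+o(1)$. After a summation by parts, the latter converges to
\[ -\int\partial_k(g\times m^\delta)\cdot m=\int g\cdot(m^\delta\times\partial_km). \]
The bound on $\nabla m$ allows us to let $\delta\to0$.

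Choose a sequence $(f_i)$ dense in $C_c^\infty$. The coordinates $\int f_i\cdot m$ identify the unit ball of $L^\infty$ with a compact subset of $\bR^{\mathbb N}$. We have shown that every polynomial $\mathcal P$ in these coordinates satisfies
\begin{gather*}
\frac d{dt}\int\mathcal P\,d\mu_t=\int\sum_i\mathcal V_i\,\partial_i\mathcal P\,d\mu_t,\\
\mathcal V_i(m)=-\frac1s\int\big(D_{jk}\,\partial_jf_i\cdot(m\times\partial_km)+f_i\cdot(m\times\nabla_nv)\big),
\end{gather*}
with $\mathcal V_i\in L^1(d\mu_t\,dt)$. By approximation, the same holds for smooth functions of finitely many coordinates. The superposition principle \cite[Theorem 7.1]{AT} states that a weakly continuous probability solution of such a continuity equation on $\bR^{\mathbb N}$, with integrable Borel components $\mathcal V_i$, is the family of time marginals of a probability measure on integral curves of $\mathcal V$. These curves are weak solutions of (\ref{eq:LL}), and the remaining properties follow by Fubini's theorem. \qed

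\section{Control of error terms}\label{sec:err}

It remains to prove (\ref{eq:bb}), (\ref{eq:Bb}) and (\ref{eq:repl}). The hypotheses of Proposition \ref{prop} are in force throughout. Excitations of zero momentum are described by the nonnegative form
\[ (A|A')_n=\sum_x\big(\omega_n(A^*A'_x)-\omega_n(A^*)\omega_n(A')\big),\qquad|A|_n^2=(A|A)_n . \]
We have $|A|_n\le Cr^{d/2}\|A\|$ for $A$ supported in $Q_r$, so the form is well defined on $\cA$ and expansions converge in it. Elements of $\cI$ and differences $(\tau_z-1)A$ are null vectors. We write $\Omega$ for the GNS vector of $\omega_n$, and $C_0=\sum_xc_x$.

\begin{lemma}\label{lm:proj}
Let $N$ be a vector operator with $N^*\in\cI$. Each of its components satisfies the gap estimate
\begin{equation}\label{eq:gap}
|N|_n^2\le C_0\,(N|[H,N])_n .
\end{equation}
There is $\kappa\in\mathbb C^d$ such that
\begin{equation}\label{eq:kappa}
\sum_xx_k\,\omega_n(S_x^\alpha N^\beta)=\tfrac12\kappa_kG^{\alpha\beta}(n).
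\end{equation}
If $|N|_n=0$ for all $n$, which is always the case when $p=1$, then
\begin{equation}\label{eq:proj}
|\av{\phi\,(N-\kappa_kT_k)}|\le Ch^2\|\phi\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{prop}(ii), $N$ has an expansion into vector operators with $P_{Q_r}N^{(r)}=0$. Fix $r$, and write $Q=Q_r$ and $p_Q=\prod_{z\in Q}p_z$.

We first treat $p_QN^{(r)}$. Apply its three spherical components to $|{\uparrow}\rangle^{\otimes Q}$. The raising component gives zero, because the range of $p_Q$ contains no higher weight. The middle component gives a multiple of $|{\uparrow}\rangle^{\otimes Q}$, which vanishes because $P_QN^{(r)}=0$. The lowering component gives a one-magnon vector
\[ \sum_{z\in Q}\lambda^{(r)}_z(\sigma^1_z-i\sigma_z^2)|{\uparrow}\rangle^{\otimes Q},\qquad|\lambda_z^{(r)}|\le C\|N^{(r)}\| . \]
It is orthogonal to the range of $P_Q$, so $\sum_z\lambda^{(r)}_z=0$. By rotation covariance,
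\[ p_QN^{(r)}P_Q=\sum_z\lambda_z^{(r)}\sigma_zP_Q . \]
It follows that $\omega_n(S^\alpha_xN^{(r)\beta})=\frac12\lambda_x^{(r)}G^{\alpha\beta}(n)$, where $\lambda^{(r)}=0$ outside $Q$. This proves (\ref{eq:kappa}) with $\kappa_k=\sum_{r,z}z_k\lambda_z^{(r)}$.

By telescoping along paths from the origin, we can write $\sum_z\lambda^{(r)}_z\sigma_z=\sum_z\gamma^{(r)}_{z,k}\tau_z\nabla_k\sigma$, using only bonds in $Q$. The coefficients satisfy $\sum_z\gamma^{(r)}_{z,k}=\sum_zz_k\lambda_z^{(r)}$ and $|\gamma^{(r)}_{z,k}|\le Cr^d\|N^{(r)}\|$. Since $\nabla_k\sigma$ has zero symbol, it agrees with $T_k$ on the range of $P_{\{0,e_k\}}$. Therefore
\[ \Xi^{(r)}=p_QN^{(r)}-\sum_z\gamma^{(r)}_{z,k}\tau_zT_k\qquad\text{satisfies}\qquad\Xi^{(r)}=(1-P_Q)\Xi^{(r)}(1-P_Q). \]

We sort $(1-p_Q)N^{(r)}$ by the first site, in lexicographic order, that lies outside the range of $p$. Let $\pi^{(r)}_z=(1-p_z)\prod_{z'\in Q,\,z'<z}p_{z'}$, so that $\sum_{z\in Q}\pi^{(r)}_z=1-p_Q$. Moving this site to the origin, define
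\[ N^\sharp=\sum_r\sum_{z\in Q_r}\tau_{-z}(\pi_z^{(r)}N^{(r)})\in\cA . \]
Then $N^\sharp=(1-p)N^\sharp$, and
\begin{equation}\label{eq:dec}
N=\kappa_kT_k+N^\sharp+\sum_r\Xi^{(r)}+\sum_r\sum_{z\in Q_r}(\tau_z-1)\Big(\gamma^{(r)}_{z,k}T_k+\tau_{-z}(\pi_z^{(r)}N^{(r)})\Big).
\end{equation}

Since $T_k-\nabla_k\sigma\in\cI$, all terms on the right other than $N^\sharp$ are null vectors. In the GNS space, the projections $\pi_x=(1-p_x)\prod_{z<x}p_z$ are mutually orthogonal. The vector $N^\sharp_x\Omega=\sum_z\pi_xN_z\Omega$ lies in the range of $\pi_x$. Hence
\begin{equation}\label{eq:sharp}
|N|_n=|N^\sharp|_n=\|N^\sharp\Omega\|\le\Big\|\sum_z(1-p)N_z\Omega\Big\| .
\end{equation}
Apply $1-p\le\sum_xc_x\Phi_x$ to the vector $\sum_{|z|\le R}N_z\Omega$, and let $R\to\infty$. This is allowed because $B_xN_z\Omega=[B_x,N_z]\Omega$ is absolutely summable in $z$, uniformly in $x$. We obtain
\[ |N|_n^2\le C_0\Big\|\sum_zBN_z\Omega\Big\|^2=C_0\sum_{z,z'}\omega_n(N_z^*[\Phi,N_{z'}])=C_0\,(N|[H,N])_n . \]

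Suppose finally that $|N|_n=0$ for all $n$. By (\ref{eq:sharp}), this is automatic if $p=1$, and it implies $N^\sharp\in\cI$. Proposition \ref{prop} then gives
\[ |\av{\phi N^\sharp}|\le\|\phi\|_\infty\av{1-p}^{1/2}\av{N^{\sharp*}N^\sharp}^{1/2}\le Ch^2\|\phi\|_\infty, \]
as well as $|\av{\phi\,\Xi^{(r)}}|\le Cr^{2d+2}h^2\|\Xi^{(r)}\|\,\|\phi\|_\infty$. Each operator $A$ to which $\tau_z-1$ is applied in (\ref{eq:dec}) has a left factor $q_k$ or $1-p$. A summation by parts therefore gives
\[ |\av{\phi\,(\tau_z-1)A}|\le Ch^2|z|\,\|A\|\,\|\nabla\phi\|_\infty . \]
These bounds are summable in $r$, which proves (\ref{eq:proj}).
\end{proof}

\begin{lemma}\label{lm:corr}
Formula (\ref{eq:D}) defines a real symmetric matrix $D>0$. There are self-adjoint vector operators $K_j$, equal to zero if $p=1$, such that the operators (\ref{eq:b}) satisfy (\ref{eq:bb}) and (\ref{eq:Bb}).
\end{lemma}

\begin{proof}
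Let $N^0_j=B\sum_xi[x_jS_x,B]$, so that $N_j^{0*}\in\cI$. We first choose $K_j$ such that
\begin{equation}\label{eq:null}
|Bb_j|_n=0\qquad\text{for all }n .
\end{equation}
If $p=1$, then $K_j=0$ works by Lemma \ref{lm:proj}. Otherwise, take a real even Schwartz function $w$ with $\int w=1$, whose Fourier transform $\hat w(\lambda)=\int e^{i\lambda t}w(t)\,dt$ is supported in $|\lambda|\le1/(2C_0)$. The function $\tilde w(t)=\int_{-\infty}^tw-\mathbf 1_{t>0}$ is odd and decays rapidly. Writing $A(t)=e^{itH}Ae^{-itH}$, we set
\[ \bar N_j=\int w(t)N^0_j(t)\,dt,\qquad K_j=\int\tilde w(t)\,(N_j^0+N_j^{0*})(t)\,dt . \]
These are vector operators, by Appendix \ref{sec:LR}. The states $\omega_n$ are stationary, so $\bar N_j^*\in\cI$.

By Bochner's theorem, each component satisfies $(N_j^0|N^0_j(t))_n=\int e^{i\lambda t}d\mu(\lambda)$ for some finite measure $\mu\ge0$. Hence
\[ |[H,\bar N_j]|_n^2=\int\lambda^2|\hat w|^2d\mu\le(2C_0)^{-2}|\bar N_j|_n^2 . \]
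Together with (\ref{eq:gap}), this forces $|\bar N_j|_n=0$. An integration by parts gives $i[H,K_j]=N_j^0+N_j^{0*}-\bar N_j-\bar N_j^*$. Modulo null vectors, we therefore have
\[ Bb_j\equiv Bb_j+b_jB=N_j^0+N_j^{0*}+\sum_xi[\tau_xK_j,\Phi]\equiv N_j^0+N_j^{0*}-i[H,K_j]\equiv0, \]
which is (\ref{eq:null}).

For any $K=K^*\in\cA$, it follows that
\begin{equation}\label{eq:orth}
\omega_n\Big(\sum_xi[K_x,B]\,b_j\Big)=i\,(K|Bb_j)_n=0 .
\end{equation}
Let $\kappa_{jk}$ be the coefficients given by Lemma \ref{lm:proj} for $N=Bb_j$, and define $D_{kj}=i\kappa_{jk}$. By (\ref{eq:orth}) and (\ref{eq:kappa}),
\[ \omega_n(b_k^\alpha b_j^\beta)=i\sum_xx_k\,\omega_n(S^\alpha_xBb_j^\beta)=\tfrac12D_{kj}G^{\alpha\beta}(n). \]
In particular $D_{kj}=2\omega_\uparrow(b_k^1b_j^1)$ is hermitian. Since $\tilde w$ is odd, $\Theta K_j=-K_j$ and $\Theta b_j=b_j$. Moreover $\omega_n(\Theta A)=\overline{\omega_{-n}(A)}$ and $\overline{G(-n)}=G(n)$. Hence $D$ is real. The orthogonality (\ref{eq:orth}) shows that $K=\xi_jK_j^1$ attains the infimum in (\ref{eq:D}), so the two definitions of $D$ agree. This proves (\ref{eq:bb}).

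For each $k$ we have $2T_k=\nabla_k\sigma+iJ_k+q_k(\nabla_k\sigma)q_k$. The last term has average $O(h^2)$, so (\ref{eq:Bb}) follows from (\ref{eq:proj}).

To see that $D>0$, take $n=\,\uparrow$ and $\psi_R=\sum_{|x|\le R}\xi_j(x_jS^1_x+\tau_xK^1_j)\Omega$. As $R\to\infty$, we have $\langle T_k^1\Omega,\psi_R\rangle\to\xi_k/2$ and $\|B_x\psi_R\|^2\to\frac12\xi\cdot D\xi$. Also $\|B_x\psi_R\|\le C(1+|x|)|\xi|$. Since $T_k^1\Omega$ is in the range of $q_k$, (\ref{eq:stab}) and dominated convergence give $\xi_k^2\le C\,\xi\cdot D\xi$.
\end{proof}

The Cauchy-Schwarz inequality alone would give an error $\cN^{1/2}$ in (\ref{eq:repl}), because of terms that flip two nearby spins. This is too large for Gronwall's lemma. We use the energy bound to move the two spins apart.

\begin{lemma}\label{lm:repl}
Let $A$ be a family built from observables of finite spin, and let $m:\bT^d\to\bS^2$ be smooth. Then (\ref{eq:repl}) holds. The error bound is uniform when $m$ and the coefficients of $A$ range over bounded subsets of $C^1$.
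\end{lemma}

\begin{proof}
By Proposition \ref{prop}(iii) and linearity, we may assume that $A$ is a real function times a monomial (\ref{eq:mono}). Insert $\sigma_x=m(hx)+W_x$ and expand. The terms of degree zero and one in $W$ give the right side of (\ref{eq:repl}), up to $O(h)$. After a shift of the summation variable, each remaining term equals $\Gamma(0)$, where
\[ \Gamma(z)=h^d\sum_{x\in\Lambda}\ex{F_xW^\beta_{x+z}}=h^d\sum_{x\in\Lambda}\ex{F_{x-z}W_x^\beta}. \]
Here $F_x$ is a bounded, real, periodic coefficient times a nonempty product of components of $W$, at distinct sites among $x-e_1,\dots,x-\ell e_1$.

For a finitely supported real function $\theta$, let $F_x[\theta]=\sum_z\theta(z)F_{x-z}$. We claim that
\begin{equation}\label{eq:var}
\Big(h^d\sum_{x\in\Lambda}\ex{F_x[\theta]^2}\Big)^{1/2}\le C\big(\|\theta\|_2+\|\theta\|_1\cN^{1/2}\big).
\end{equation}
Let $\tilde\Pi_x$ be the product of the projections $\Pi_z$ over the support of $F_x$. Then $\tilde\Pi_xF_x\tilde\Pi_x=0$ and $h^d\sum_{x\in\Lambda}\ex{1-\tilde\Pi_x}\le C\cN$. Write
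\[ F_x=F_x(1-\tilde\Pi_x)+U_x^*,\qquad U_x=\tilde\Pi_xF_x=U_x(1-\tilde\Pi_x). \]
The first part contributes at most $C\|\theta\|_1\cN^{1/2}$ to (\ref{eq:var}). For the second part we expand the square. Overlapping pairs give at most $C\|\theta\|_2^2$. Disjoint pairs satisfy
\[ |\ex{U_xU_{x'}^*}|=|\ex{U_{x'}^*U_x}|\le C\ex{1-\tilde\Pi_x}^{1/2}\ex{1-\tilde\Pi_{x'}}^{1/2}, \]
and give at most $C\|\theta\|_1^2\,\cN$. This proves (\ref{eq:var}).

Consider the P\'olya urn walk on $\mathbb N_0^d$. It starts at $0$ and steps from $z$ to $z+e_j$ with probability $(z_j+1)/(|z|_1+d)$. After $l$ steps it is uniformly distributed on $\{|z|_1=l\}$. Stop it at an independent time, uniform in $\{R+1,\dots,2R\}$. Let $\chi$ be the law of the endpoint, and let $\theta_j(z)$ be the probability of using the step from $z$ to $z+e_j$. Then
\[ \|\chi\|_1=1,\qquad\|\chi\|_2^2\le CR^{-d},\qquad\|\theta_j\|_1\le2R,\qquad\|\theta_j\|_2^2\le C\sum_{l=1}^{2R}l^{1-d}. \]
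Telescoping $\Gamma$ along the walk gives
\[ \Gamma(0)=h^d\sum_{x\in\Lambda}\Big(\ex{F_x[\chi]W^\beta_x}-\sum_j\ex{F_x[\theta_j](W^\beta_{x+e_j}-W^\beta_x)}\Big). \]
The operators $F_x[\chi]$ and $F_x[\theta_j]$ act on sites with first coordinate smaller than $x_1$. They therefore commute with all observables at $x$ and $x+e_j$. Since $\Pi_xW_x\Pi_x=0$, and since $\nabla_j\sigma$ has zero symbol,
\begin{align*}
|\ex{F_x[\chi]W^\beta_x}|&\le C\ex{1-\Pi_x}^{1/2}\ex{F_x[\chi]^2}^{1/2},\\
|\ex{F_x[\theta_j](W^\beta_{x+e_j}-W^\beta_x)}|&\le C\big(\ex{\tau_xq_j}^{1/2}+h\big)\ex{F_x[\theta_j]^2}^{1/2}
\end{align*}
for each $j$. By (\ref{eq:var}) and Proposition \ref{prop}(i),
\[ |\Gamma(0)|\le C\Big(\cN+R^{-d}+h^2R^2+h\max_j\|\theta_j\|_2\Big). \]
The choice $R=\lceil h^{-2/(d+2)}\rceil$ gives $|\Gamma(0)|\le C(\cN+\eps_h)$.
\end{proof}

\appendix

\section{Lieb-Robinson bounds}\label{sec:LR}

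We use the following facts, proved in \cite{NOS} for spins and in \cite{NSY} for fermions. Consider a self-adjoint interaction $\sum_X\Psi(X)$ with
\[ \sum_{X\ni x,z}\|\Psi(X)\|\le C(1+|x-z|)^{-d-1}. \]
Its finite volume evolutions converge to a strongly continuous group of automorphisms, whose generator is given on local observables by the commutator. This applies to all the interactions above. Since the generator is closed, the same formula holds on $\cA$. If the interaction decays exponentially and $A$ is supported in $Q_r$, then
\[ \|A(t)-[A(t)]_{r+l}\|\le C\|A\|\,r^de^{C|t|-cl}. \]
For $A\in\cA$ we apply this bound to $[A]_{\lfloor r/2\rfloor}$, and obtain $\|A(t)-[A(t)]_r\|\le C_{A,k}(1+|t|)^kr^{-k}$ for every $k$. Integrals of $A(t)$ against rapidly decaying functions therefore converge in $\cA$.

\section{The Hubbard model}\label{sec:hub}

Let $c_r=(c_{r\uparrow},c_{r\downarrow})$ annihilate electrons at $r$, where $r$ is either a point $x\in\bZ^d$ or the midpoint $u$ of a bond. Write $u\sim x$ if $|u-x|=1/2$, and let $n_{r\mu}=c^*_{r\mu}c_{r\mu}$. Tasaki's model \cite{Ta} is
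\begin{gather*}
H=-\sum_xa_x^*a_x+\lambda\sum_uf_u^*f_u+U\sum_rn_{r\uparrow}n_{r\downarrow},\\
a_x=c_x-\nu\sum_{u\sim x}c_u,\qquad f_u=c_u+\nu\sum_{x\sim u}c_x,
\end{gather*}
where the quadratic terms are summed over spin. Tasaki proved that its ground states are ferromagnetic, by decomposing $H$ into local terms. We use a decomposition of the same kind to obtain (\ref{eq:stab}).

\begin{proposition}
Let $0<\nu\le1$, and let $\lambda$ and $U$ be sufficiently large, depending on $d$ and $\nu$. Up to a constant, $H$ satisfies Condition 1 with $s=1/2$, in a basis of exponentially localized orbitals.
\end{proposition}

\begin{proof}
The orbitals $a_x$ are orthogonal to the orbitals $f_u$. Together they span the one-particle space, since the change of basis is the identity plus an antisymmetric matrix. The two Gram matrices are real, have finite range, and are bounded below by $1$. Their inverse square roots therefore decay exponentially, and produce orthonormal orbitals $\hat a_x$ and $\hat f_u$. We assign $\hat a_x$ and $\hat f_{x+e_j/2}$, $j=1,\dots,d$, to the site $x$. Let $p$ project onto the states with exactly one electron, occupying $\hat a$.

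Put $g=1+2d\nu^2$, and define
\[ \Phi=g-a_0^*a_0+\frac\lambda2\sum_{u\sim0}f_u^*f_u+\frac U2\Big(n_{0\uparrow}n_{0\downarrow}+\sum_{u\sim0}n_{u\uparrow}n_{u\downarrow}+\frac1{2d}\sum_{|z|=1}n_{z\uparrow}n_{z\downarrow}\Big). \]
Its translates sum to $H$ up to a constant. It has the required symmetries, and $\omega_n(\Phi)=0$. Let $F$ be the value of $\Phi-g+a_0^*a_0$ at $\lambda=U=1$.

For doublets $\phi,\chi$ of mutually anticommuting operators, the singlet $\ps(\phi,\chi)=\phi_\downarrow\chi_\uparrow-\phi_\uparrow\chi_\downarrow$ is bilinear and symmetric. The operators $R$ with $R^*R\le CF$ for some $C$ form a left ideal. It contains $f_u$ for $u\sim0$, and $\ps(c_r,c_r)$ for each $r$ that occurs in $F$. Since $c_u=f_u-\nu(c_0+c_{2u})$, it also contains $\ps(c_0,c_z)$ for $|z|=1$. Now
\begin{equation}\label{eq:a0}
a_0=gc_0+\beta-\nu\sum_{u\sim0}f_u,\qquad\beta=\nu^2\sum_{|z|=1}c_z .
\end{equation}
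Hence $a_{0\downarrow}a_{0\uparrow}=\beta_\downarrow\beta_\uparrow+R$, with $R$ in this ideal.

Let $E_0$ and $E_2$ project onto the states in which the orbital $a_0$ is empty and doubly occupied, respectively. They commute with $\beta$. Multiplying the last identity by $E_0$ from the left gives
\[ g\|E_2\psi\|\le2d\nu^4\|E_0\psi\|+\|R\psi\| . \]
Since $2d\nu^4<g$, it follows that $g-a_0^*a_0=g(E_0-E_2)\ge cE_0-CF$. For large $\lambda$ and $U$, we conclude that
\begin{equation}\label{eq:hub}
\Phi\ge c\,(E_0+F).
\end{equation}
We take $B=\Phi^{1/2}$. It is a polynomial in finitely many $c_r$ and $c_r^*$, so it is exponentially localized in the new basis.

Let $\|R\|_\Phi$ be the least constant such that $R^*R\le\|R\|_\Phi^2\sum_x(1+|x|)^{-d-3}\Phi_x$. It obeys the triangle inequality and $\|AR\|_\Phi\le\|A\|\|R\|_\Phi$, and it grows at most polynomially under translations. By (\ref{eq:hub}), it is finite for $f_u$, for $\ps(a_x^*,a_x^*)$, and for $\ps(c_x,c_z)$ with $|x-z|\le1$.

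It is also finite for $\ps(a_x^*,a_z^*)$ with $|x-z|=1$. Indeed, $\{c_{x\mu},a^*_{z\mu'}\}=\delta_{xz}\delta_{\mu\mu'}$ on $\bZ^d$, so the operators $c_x,c_z,a_x^*,a_z^*$ act algebraically as on a multiple of the two-site Fock space. There, a vector annihilated by the singlets just listed is a triplet with one particle on each site. It is therefore annihilated by $\ps(a_x^*,a_z^*)$. In finite dimensions, this inclusion of kernels gives the required operator inequality.

To reach distant pairs, let $(\phi,\chi)$ be either $(c,a^*)$ or $(a^*,c)$, and let $x,y,z\in\bZ^d$ be distinct. Polarizing the identity $\phi_\mu\ps(\phi,\phi)=0$ gives
\[ \phi_{y\mu}\,\ps(\phi_x,\phi_z)=-\phi_{x\mu}\,\ps(\phi_y,\phi_z)-\phi_{z\mu}\,\ps(\phi_x,\phi_y). \]
Normal ordering gives $1=\phi_{y\downarrow}\phi_{y\uparrow}\chi_{y\uparrow}\chi_{y\downarrow}+\sum_\mu A_\mu\phi_{y\mu}$, with bounded $A_\mu$. We multiply this by $\ps(\phi_x,\phi_z)$, which commutes with $\chi_y$, and obtain
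\[ \|\ps(\phi_x,\phi_z)\|_\Phi\le C\big(\|\ps(\phi_x,\phi_y)\|_\Phi+\|\ps(\phi_y,\phi_z)\|_\Phi+\|\ps(\chi_y,\chi_y)\|_\Phi\big). \]
Bisecting a shortest path from $x$ to $z$, and repeating, takes $O(\log|x-z|)$ rounds. So $\|\ps(\phi_x,\phi_z)\|_\Phi$ grows at most polynomially in $|x|+|z|$.

By (\ref{eq:a0}) and the exponential decay of the change of basis, $\|\cdot\|_\Phi$ is therefore finite for $\hat f_u$, $\ps(\hat a_x,\hat a_z)$ and $\ps(\hat a_x^*,\hat a_x^*)$. On the two sites $0$ and $e_j$, the common kernel of these operators is the range of $P_{\{0,e_j\}}$. Hence $\|q_j\|_\Phi<\infty$, which is (\ref{eq:stab}).
\end{proof}

\end{document}
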